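\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\Fuk}{\operatorname{\mathfrak{Fuk}}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Hom}{\operatorname{Hom}}
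\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dlog}{d\log}

\title{Mirrors of Weinstein manifolds and\\
exact Lefschetz fibrations have maximal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a smooth variety mirror to a Weinstein manifold
carries a logarithmic volume form with maximal boundary,
and that a smooth projective variety mirror to an exact Lefschetz
fibration of the same dimension has a maximally degenerate
anticanonical divisor.
It follows that the derived category of a consistent dimer model
is never the wrapped Fukaya category of a Weinstein manifold,
and that some del Pezzo surfaces have no exact mirror of dimension two.
\end{abstract}

\section{Introduction}

Homological mirror symmetry \cite{Kon} identifies the derived category
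of coherent sheaves on a variety with a Fukaya category.
In the exact setting, the latter is either the wrapped Fukaya category
of a Weinstein manifold, or Seidel's category of vanishing cycles
of an exact Lefschetz fibration \cite{Sei}.
The known mirror pairs of this kind include the following:
\begin{itemize}
\item
Every two-dimensional toric Fano stack is mirror to an exact Lefschetz
fibration, which Futaki and Ueda build from a dimer model \cite{FU}.
They also embed the derived category of nilpotent representations
of the dimer algebra into the Fukaya category of an exact symplectic
manifold.
\item
A rational surface with an anticanonical cycle of rational curves
and with trivial period point is mirror to an exact Lefschetz fibration
\cite{HK}.
\item
Toric boundary divisors are mirror to hypersurfaces in algebraic tori
\cite{GS}.
\item
The resolved conifold becomes mirror to an affine threefold
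after a divisor is removed \cite{CPU}.
\end{itemize}
In each case the variety comes with a volume form which has simple poles
along a boundary, and this boundary is as degenerate as it can be.
The Strominger--Yau--Zaslow picture suggests that this is forced
(cf.\ \cite{Aur, GHK}),
but in the works above it is a hypothesis.
The general restrictions on a mirror known to us are much weaker.
Ganatra \cite{Gan} proves that a non-zero quotient of the wrapped
Fukaya category of a Weinstein manifold is never proper,
and estimates for the Rouquier dimension \cite{BC, HHL}
bound the dimension of a mirror.

This paper shows that the maximal boundary is indeed forced,
in every dimension.
Weinstein manifolds will be of finite type
and equipped with a trivialization of the canonical bundle,
which defines the $\bZ$-grading.
We write $\cW(M)$ for the category of perfect modules
over the wrapped Fukaya category of $M$.
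Coefficients are complex unless otherwise stated,
and equivalences are those of differential graded (dg) categories.

A rational $n$-form is a {\em dlog form} if it is a $\bC$-linear
combination of forms $\dlog h_1 \wedge \dots \wedge \dlog h_n$,
where the $h_i$ are rational functions.
A regular $n$-form on a smooth $n$-dimensional variety
has {\em maximal boundary} if, on every smooth compactification
with simple normal crossing boundary, it has at most simple poles
and has a non-zero iterated residue at some point
where $n$ boundary components meet.

\begin{theorem} \label{th:weinstein}
Let $M$ be a Weinstein manifold of real dimension $2n > 0$
and $U$ be a smooth connected variety.
Assume that $D^b \coh U$ is equivalent to $\cW(M)$
or to a quotient of $\cW(M)$.
Then $\dim U = n$, and $U$ carries a nowhere-vanishing dlog $n$-form.
This form has maximal boundary.
\end{theorem}

For an exact Lefschetz fibration $p$,
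let $\Fuk p$ be the directed category
of a distinguished basis of graded vanishing cycles.
We allow these to carry arbitrary local systems of rank one.

\begin{theorem} \label{th:lefschetz}
Let $p$ be an exact Lefschetz fibration with Weinstein fiber
and with total space of real dimension $2n \ge 4$.
Let $Y$ be a smooth connected projective variety such that
$$
 D^b \Fuk p \cong D^b \coh Y .
$$
Then $n \ge \dim Y$.
If $n = \dim Y$, then there is an anticanonical divisor $D \subset Y$
such that the $n$-form with divisor $-D$ is a dlog form.
In particular, $D$ is reduced, and the pair $(Y, D)$ is log canonical
with a zero-dimensional log canonical center.
\end{theorem}

Since quotients are allowed, Theorem \ref{th:weinstein} applies to smooth
open subsets of singular varieties and of stacks.
It has the following consequences:

\begin{corollary} \label{cor:weinstein}
Let $M$ be a Weinstein manifold of real dimension $2n > 0$.
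\begin{enumerate}
\item
If $\cW(M) \cong D^b \coh X$ for a proper simple normal crossing
variety $X$, then every component of $X$ has dimension $n$
and contains a point where $n+1$ components meet.
\item
If a variety $X$ has an open subset of the form $\bA^1 \times Z$,
then $D^b \coh X$ is not a quotient of $\cW(M)$.
\item
If $\bC \Gamma$ is the algebra of a consistent dimer model,
then $D^b \operatorname{mod} \bC \Gamma$ is not a quotient of $\cW(M)$.
\end{enumerate}
\end{corollary}

The first part says that the mirror of a large volume limit
has to be a large complex structure limit.
The second part covers affine spaces and total spaces of canonical
bundles, and explains why a divisor is removed in \cite{CPU}.
The third part shows that the embedding of nilpotent representations
in \cite{FU} cannot be improved to an equivalence between all
representations and a wrapped Fukaya category.
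By contrast, Ginzburg algebras with zero potential
are realized by plumbings \cite{KL}.

In the dimension considered in \cite{FU}, every fiber is Weinstein,
and we obtain a converse to the theorem of Hacking and Keating
\cite{HK}, up to torsion in the period point:

\begin{corollary} \label{cor:surface}
Let $Y$ be a smooth projective surface which is mirror to
an exact Lefschetz fibration on a 4-manifold.
Then $Y$ is rational and has an anticanonical cycle $D$ of rational curves.
If the local systems are trivial,
then the period point of $(Y, D)$ has finite order.
In particular, the del Pezzo surface
$$
 \{ w^2 = z^3 + x^6 + y^6 \} \subset \bP(1,1,2,3)
$$
has no such mirror, for any choice of local systems.
\end{corollary}

This surface does have a non-exact mirror with compact fibers \cite{AKO}.
Our conditions are necessary ones, and we do not prove that they suffice.
The $\bZ$-grading cannot be dropped, since $\cW(T^* S^3)$ is the category
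of perfect modules over $\bC[t]$ with $\deg t = -2$,
which modulo two looks like the affine line.

The mechanism behind both theorems is that the Calabi--Yau structure
of $\cW(M)$ comes from a version of algebraic $K$-theory.
We prove this by induction along iterated Lefschetz fibrations.
The idea of assembling Calabi--Yau structures from simple pieces
is due to Brav and Dyckerhoff \cite{BD} and to Shende and Takeda \cite{ST}.
Lazarev \cite{Laz} relates the middle cohomology of $M$
to $K_0$ and the Dennis trace,
and Fock and Goncharov \cite{FG} lift the 2-form of a cluster variety
to $K_2$.

Section \ref{sc:functor} contains the algebraic form of the inductive step.
Section \ref{sc:class} carries out the induction.
In Section \ref{sc:form}, we show that the resulting volume form
is a dlog form, which gives Theorem \ref{th:weinstein}.
Theorem \ref{th:lefschetz} is proved in Section \ref{sc:divisor}.
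Section \ref{sc:arithmetic} treats periods, and shows that
mirrors over $\bF_p$ are Frobenius split.

\section{A Calabi--Yau class from a Lefschetz functor}
\label{sc:functor}

In this section we work over an arbitrary field $k$,
and identify a dg category with its category of perfect modules.
We start from some standard facts on bimodules (see e.g.\ \cite{BD}):
\begin{itemize}
\item
A bimodule $P$ over $\cC$ acts on modules by a functor $T \mapsto P(T)$.
The category $\cC$ is {\em smooth} if the diagonal bimodule $\Delta_\cC$
is perfect.
Writing $P^!$ for the dual of a perfect bimodule $P$, one then has
$$
 \HH_m(\cC; P) = \Hom(\Delta_\cC^![m], P).
$$
An element of $\HH_m(\cC) = \HH_m(\cC; \Delta_\cC)$ is a
{\em Calabi--Yau class} of degree $m$
if it is an isomorphism of bimodules.
\item
If $P$ is a perfect bimodule and $T$, $T'$ are modules whose values have
finite-dimensional cohomology, then there is a duality
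\begin{equation} \label{eq:duality}
 \hom(P^!(T), T') \cong \hom(P(T'), T)^\vee
\end{equation}
which is natural in $P$.
\item
A functor $f : \cC \to \cA$ between smooth categories induces a functor
$f_!$ on bimodules, which commutes with duals of perfect bimodules.
Let $g$ be the right adjoint of $f$ on module categories.
The bimodule $f_! \Delta_\cC$ acts as $fg$,
and the counit is a morphism $u : f_! \Delta_\cC \to \Delta_\cA$.
We write $\Phi$ for the cone of $u$.
\item
The map $\HH_m(\cC) \to \HH_m(\cA)$ factors through
$\HH_m(\cA; f_! \Delta_\cC)$, where $\sigma$ goes to $f_! \sigma \circ u^!$.
Hence a relative class $\tau \in \HH_{m+1}(\cA, \cC)$
with boundary $\sigma \in \HH_m(\cC)$ determines a morphism
$$
 \bar\tau : \Delta_\cA^![m+1] \to \Phi,
$$
whose composition with $\Phi \to f_! \Delta_\cC[1]$
is $f_! \sigma \circ u^!$ up to shift and sign.
\item
A {\em quotient} $q : \cA \to \cQ$ is the idempotent completion
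of the quotient by a thick subcategory.
It satisfies $q_! \Delta_\cA \cong \Delta_\cQ$.
Thus a quotient of a smooth category is smooth,
and $q$ takes Calabi--Yau classes to Calabi--Yau classes.
\end{itemize}

\begin{definition}
Let $m \ge 0$ and let $\cC$ be smooth.
A functor $f : \cC \to \cA$ is a {\em Lefschetz functor} of degree $m$
if $\cA$ is proper and has a full exceptional collection
$(T_1, \dots, T_r)$ such that
$$
 \hom(\Phi(T_i), T_j) \cong
 \begin{cases}
  0 & i < j, \\
  k[-m-1] & i = j.
 \end{cases}
$$
\end{definition}

By adjunction, there is an exact triangle
\begin{equation} \label{eq:triangle}
 \hom(\Phi(T_i), T_j) \to \hom(T_i, T_j)
 \xrightarrow{\ g\ } \hom(gT_i, gT_j).
\end{equation}
So the definition says that $\cA$ is the directed subcategory
on the objects $gT_i$, and that each of these has the endomorphisms
of an $m$-sphere.

The next proposition is a variant of results in \cite{Sei2, BD}.
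What matters for us is that it holds for {\em every} Calabi--Yau class
on $\cC$, so that no comparison with a geometrically defined class
will be needed.

\begin{proposition} \label{pr:relative}
Let $f : \cC \to \cA$ be a Lefschetz functor of degree $m$,
and let $\tau \in \HH_{m+1}(\cA, \cC)$ be a class whose boundary $\sigma$
is a Calabi--Yau class.
\begin{enumerate}
\item
The morphism $\bar\tau$ is an isomorphism,
so that there is an exact triangle
\begin{equation} \label{eq:s}
 f_! \Delta_\cC \xrightarrow{\ u\ } \Delta_\cA
 \xrightarrow{\ s\ } \Delta_\cA^![m+1].
\end{equation}
\item
If $q : \cA \to \cQ$ is a quotient with $q f = 0$,
then $q_! s$ is invertible, and the image of $\tau$ in $\HH_{m+1}(\cQ)$
is the Calabi--Yau class $(q_! s)^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Evaluate $\bar\tau$ on $T_i$ and apply $\hom(-, T_j)$.
By \eqref{eq:duality} we obtain a map
$$
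 \theta_{ij} : \hom(\Phi(T_i), T_j)[1] \to \hom(T_j, T_i)^\vee[-m].
$$
Since $\cA$ is smooth and proper,
it suffices to show that all $\theta_{ij}$ are quasi-isomorphisms.
Apply the naturality of \eqref{eq:duality} to $u$.
It shows that the composition of $\theta_{ij}$ with the connecting map
of \eqref{eq:triangle} is
\begin{equation} \label{eq:composite}
 \hom(gT_i, gT_j) \xrightarrow{\ \sim\ } \hom(gT_j, gT_i)^\vee[-m]
 \xrightarrow{\ g^\vee\ } \hom(T_j, T_i)^\vee[-m],
\end{equation}
where the first arrow is induced by the isomorphism $f_! \sigma$.

If $i < j$, then the source and the target of $\theta_{ij}$ are acyclic.
If $i > j$, then $\hom(T_i, T_j)$ is acyclic,
so that the connecting map is a quasi-isomorphism.
So is $g^\vee$, by the hypothesis for the pair $j < i$,
and hence so is $\theta_{ij}$.
If $i = j$, then $g(\id) \ne 0$,
because the first term of \eqref{eq:triangle}
has no cohomology in degree zero.
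Hence \eqref{eq:composite} is surjective on cohomology.
Then so is $\theta_{ii}$,
and its source and target both have one-dimensional cohomology.
This proves the first part.

For the second part, $q_! f_! \Delta_\cC = 0$ implies that
$\Delta_\cQ = q_! \Delta_\cA \to q_! \Phi$ is an isomorphism.
The map $\HH_{m+1}(\cA, \cC) \to \HH_{m+1}(\cQ)$ is the composition
$$
 \HH_{m+1}(\cA, \cC) \to \HH_{m+1}(\cA; \Phi)
 \to \HH_{m+1}(\cQ; q_! \Phi) \cong \HH_{m+1}(\cQ).
$$
It takes $\tau$ to $q_! \bar\tau$, which is inverse to $q_! s$.
\end{proof}

\section{A $K$-theory class from a Weinstein manifold}
\label{sc:class}

Let $K(\cC)$ be the connective algebraic $K$-theory spectrum
of a $\bC$-linear dg category.
The Dennis trace $K \to \HH$ is multiplicative \cite{BGT}.
In particular, it is linear over the map of ring spectra
$K(\bC) \to \HH(\bC) = \bC$, and it factors naturally through
$$
 E(\cC) = K(\cC) \otimes_{K(\bC)} \bC .
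$$
We call a class in $\HH_m(\cC)$ {\em motivic}
if it comes from $\pi_m E(\cC)$.
Functors take motivic classes to motivic classes.
The goal of this section is the following theorem:

\begin{theorem} \label{th:motivic}
If $M$ is a Weinstein manifold of real dimension $2n$,
then $\cW(M)$ is smooth and has a motivic Calabi--Yau class of degree $n$.
\end{theorem}

The reason for passing from $K$ to $E$ is the following.
If $\cA$ has a full exceptional collection of length $r$,
then the additivity theorem gives $K(\cA) \cong K(\bC)^{\oplus r}$
as $K(\bC)$-modules, so that
\begin{equation} \label{eq:vanishing}
 \pi_m E(\cA) = 0 \qquad \text{for } m > 0.
\end{equation}

\begin{lemma} \label{lm:lift}
Let $f : \cC \to \cA$ be a Lefschetz functor of degree $m$
and $\sigma$ be a motivic Calabi--Yau class of degree $m$ on $\cC$.
If $m = 0$, assume that $\sigma$ is the trace of an element
in the kernel of $K_0(\cC) \to K_0(\cA)$.
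Then $\sigma$ is the boundary of a class $\tau \in \HH_{m+1}(\cA, \cC)$
whose image in every quotient $q : \cA \to \cQ$ with $qf = 0$
is a motivic Calabi--Yau class.
\end{lemma}

\begin{proof}
Lift $\sigma$ to $\kappa \in \pi_m E(\cC)$.
The image of $\kappa$ in $\pi_m E(\cA)$ vanishes,
by \eqref{eq:vanishing} if $m > 0$ and by assumption if $m = 0$.
Hence $\kappa$ is the boundary of an element $\tilde\kappa$
in $\pi_{m+1}$ of the cofiber of $E(\cC) \to E(\cA)$.
Let $\tau$ be the trace of $\tilde\kappa$.
If $qf = 0$, then this cofiber maps to $E(\cQ)$ compatibly with the trace,
so that the image of $\tau$ is motivic.
It is a Calabi--Yau class by Proposition \ref{pr:relative}.
\end{proof}

Now let $M$ be the total space of a Lefschetz fibration
with Weinstein fiber $F$, and regard a fiber at infinity as a stop.
We use the following results of Ganatra, Pardon and Shende
\cite{GPS1, GPS2}, which hold over $\bZ$:
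\begin{itemize}
\item
The thimbles $T_1, \dots, T_r$ of a distinguished set of vanishing paths
form a full exceptional collection in $\cW(M, F)$.
\item
The product with a small arc around the stop defines a functor
$$
 f : \cW(F) \to \cW(M, F).
$$
It takes the cocores, which generate $\cW(F)$,
to the linking disks of the stop.
\item
Removing a stop has the effect of taking the quotient by its linking disks.
If a positive isotopy passes through a stop, then the cone of the
continuation map is generated by the linking disks of that stop.
\item
If a small positive pushoff $F^+$ is added as a second stop,
then $f$ lifts to a fully faithful functor
$\tilde f : \cW(F) \to \cW(M, F \sqcup F^+)$.
\item
Morphisms can be computed by moving the source forward,
or the target backward, along an isotopy which runs into the stop.
\end{itemize}

The argument with two stops in the next proof follows Sylvan \cite{Syl}.

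\begin{lemma} \label{lm:orlov}
If $\dim M = 2n$ and $\cW(F)$ is smooth,
then $f$ is a Lefschetz functor of degree $n-1$.
\end{lemma}

\begin{proof}
Place the ends of the vanishing paths in the short arc from $F$ to $F^+$,
in the order $1, \dots, r$.
Let $T_i^-$ be the thimble obtained by moving the end of $T_i$ backward
until it lies just before $F$.
The isotopy from $T_i^-$ to $T_i$ passes through $F$ and not through $F^+$.
Since $\tilde f$ is fully faithful, it gives an exact triangle
\begin{equation} \label{eq:wrap}
 \tilde f(V_i) \to T_i \to T_i^-
\end{equation}
in $\cD = \cW(M, F \sqcup F^+)$ for some object $V_i$ of $\cW(F)$.

Move the end of $T_i^-$ backward around the circle at infinity
until it runs into $F^+$.
The thimble stays disjoint from small linking disks of $F$,
so that $\hom_\cD(\tilde f(L), T_i^-) = 0$ for every $L \in \cW(F)$.
Likewise, moving the end of $T_i$ backward into $F$ shows that there are
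no morphisms from the linking disks of $F^+$ to $T_i$.
Thus morphisms into $T_i$ do not change when $F^+$ is removed, and
$$
 \hom(L, V_i) \cong \hom_\cD(\tilde f(L), T_i)
 \cong \hom_{\cW(M,F)}(f(L), T_i).
$$
This means that $gT_i \cong V_i$, and that the first arrow of
\eqref{eq:wrap} becomes the counit in $\cW(M,F)$.
Hence $\Phi(T_i) \cong T_i^-$.

Finally, move the end of $T_i^-$ forward into $F$.
It does not cross the end of any $T_j$,
so that $\hom(T_i^-, T_j)$ is the unwrapped Floer complex.
For $i < j$ the two thimbles are disjoint.
For $i = j$ the thimble $T_i^-$ is a small negative pushoff of $T_i$,
and the Floer cohomology is $H_c^*(T_i) = \bC[-n]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:motivic}]
If $n = 0$, then $M$ is a finite set of points.
The trace of the sum of their classes, each with any grading,
is a motivic Calabi--Yau class.

Let $n > 0$.
By Giroux and Pardon \cite{GP}, $M$ is deformation equivalent to the total
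space of a Lefschetz fibration with Weinstein fiber $F$.
For $n = 1$ this is just a simple branched cover of the plane.
The fiber inherits a trivialization of the canonical bundle,
so that $\cW(F)$ is smooth and has a motivic Calabi--Yau class by induction.
Since $\cW(M)$ is the quotient of $\cW(M,F)$ by the image of $f$,
Lemmas \ref{lm:lift} and \ref{lm:orlov} prove the theorem for $n \ge 2$.

For $n = 1$ we have to check the additional assumption
of Lemma \ref{lm:lift}.
With our convention, a graded curve is oriented.
Grade the points $a \in F$ in such a way that the arcs $f(a)$
follow the orientation of the boundary of $M$.
After wrapping, these arcs run once along the whole boundary.
Hence $\sum_a \chi(f(a), T_i)$ is the intersection number
of $T_i$ with the boundary.
It is zero, because the arc $T_i$ enters $M$ at one end
and leaves at the other.
The Euler form of an exceptional collection is unimodular,
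so that $\sum_a [f(a)] = 0$ in $K_0(\cW(M,F))$.
\end{proof}

\section{The logarithmic volume form}
\label{sc:form}

For a smooth variety $U$, the Hochschild--Kostant--Rosenberg map
takes a class in $\HH_n(U)$ to a regular $n$-form.
In this section we prove the following proposition,
and deduce Theorem \ref{th:weinstein} from it:

\begin{proposition} \label{pr:dlog}
The $n$-form associated with a motivic class in $\HH_n(U)$ is a dlog form.
\end{proposition}

For classes coming from $K_n(U)$ itself, this is a familiar property of
the Dennis trace.
Some care is needed because $\pi_n E$ also receives contributions from
lower $K$-groups.

For a finitely generated field $L$ over $\bC$,
let $\Lambda^n(L) \subset \Omega^n_{L/\bC}$ be the space of dlog forms.
Let $v$ be a divisorial valuation of $L$
with uniformizer $t$ and residue field $L_v$.
Any $\omega \in \Lambda^n(L)$ can be written as
$$
 \omega = \alpha + \dlog t \wedge \beta,
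$$
where $\alpha$ and $\beta$ are dlog forms made of units at $v$.
Hence $\omega$ has at most a logarithmic pole at $v$,
with residue $\beta|_{L_v} \in \Lambda^{n-1}(L_v)$.
The residue vanishes if and only if $\omega$ is regular at $v$,
and in this case $\omega$ restricts to the dlog form $\alpha|_{L_v}$.

Regular dlog forms are therefore preserved by restriction to smooth
divisors, and they are clearly preserved by dominant morphisms.
Any morphism of smooth varieties is locally a composition of these two types.
So regular dlog forms make up a subsheaf $\Lambda^n \subset \Omega^n$
on the big Zariski site of smooth varieties.

\begin{lemma} \label{lm:BG}
Let $G$ be a product of general linear groups,
and $BG$ be its simplicial classifying scheme.
Then $H^*(BG, \Lambda^n) \to H^*(BG, \Omega^n)$ is an isomorphism.
\end{lemma}

\begin{proof}
The kernel of the surjection $K^M_*(L) \otimes \bC \to \Lambda^*(L)$
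from Milnor $K$-theory is preserved by field extensions and by products.
It is preserved by tame symbols, since these correspond to residues.
It is also preserved by norms, because in a Galois closure
the norm becomes the sum of the conjugates.
Hence $\Lambda^*$ is a cycle module in the sense of Rost \cite{Ros},
and $\Lambda^n$ is its sheaf of unramified elements.
By \cite[Sections 6 and 8]{Ros}, the cohomology of $\Lambda^n$
on a smooth variety $Z$ is homotopy invariant,
and is computed by the Gersten complex
$$
 \bigoplus_{z \in Z^{(0)}} \Lambda^n(\bC(z)) \to
 \bigoplus_{z \in Z^{(1)}} \Lambda^{n-1}(\bC(z)) \to \dots \to
 \bigoplus_{z \in Z^{(n)}} \bC .
$$
In particular, it does not change when a closed subset
of codimension greater than $n$ is removed.

Let $V$ be a representation of $G$ by tuples of long rectangular matrices,
and $V^\circ \subset V$ be the locus of tuples of full rank.
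We may assume that the complement has codimension greater than $n$.
The quotient $Z = V^\circ / G$ is a product of Grassmannians,
and $V^\circ \to Z$ is Zariski locally trivial.
Applying the above to each $V^\circ \times G^j \to G^j$, we obtain
$$
 H^*(BG, \Lambda^n) \cong H^*(Z, \Lambda^n).
$$
Filter the Gersten complex of $Z$ by Schubert cells.
A cell of codimension $c$ contributes $\Lambda^{n-c}(\bC)$ in degree $c$,
and this vanishes unless $c = n$.
Hence the cohomology is $CH^n(Z) \otimes \bC$, placed in degree $n$.
Its map to $H^n(Z, \Omega^n)$ is the cycle class map,
which is an isomorphism.

On the other hand, by a theorem of Bott (see \cite{Tot}),
$H^*(BG, \Omega^n)$ is concentrated in degree $n$,
where it has a basis of monomials in Chern classes.
For large $V$, it thus restricts isomorphically to $H^*(Z, \Omega^n)$,
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:dlog}]
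Regard $K$, $E$ and $\HH$ as presheaves of spectra
on smooth affine varieties, and put
$$
 \cR = R\Gamma_{\mathrm{Zar}}(-, \Omega^n / \Lambda^n).
$$
The Hochschild--Kostant--Rosenberg map is given by a natural chain map,
so we have morphisms of presheaves
$$
 E \to \HH \to \Omega^n[n] \to \cR[n].
$$
It suffices to show that the mapping spectrum $\Map(E, \cR)$ is zero.

The presheaves $P$ with $\Map(P, \cR) = 0$ form a class
which is closed under colimits and shifts.
The bar construction expresses $E$ as a colimit of shifts of $K$.
On affine schemes, $K$ is the spectrum associated with the groupoid
$\Vect$ of vector bundles under direct sum.
By Segal's construction \cite{Seg}, it is the colimit over $j$ of
$\Sigma^{-j} \Sigma^\infty B^j \Vect$,
and $B^j \Vect$ is a geometric realization of finite powers of $\Vect$.
So it is enough to treat $P = \Sigma^\infty_+ \Vect^{\times l}$
for $l \ge 0$.
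After Zariski sheafification, $\Vect^{\times l}$ is a disjoint union
of classifying spaces $BG$ as in Lemma \ref{lm:BG}.
That lemma gives $R\Gamma(BG, \Omega^n/\Lambda^n) = 0$, as required.
\end{proof}

\begin{lemma} \label{lm:maximal}
A non-zero regular dlog $n$-form $\omega$
on a smooth connected variety $U$ of dimension $n$ has maximal boundary.
\end{lemma}

\begin{proof}
We have seen that $\omega$ has at most a simple pole along any divisor.
Suppose that all its $n$-fold residues vanish on some compactification
with simple normal crossing boundary.
Then its cohomology class lies in the step $W_{2n-1} H^n(U)$
of the weight filtration \cite{Del}.

Restrict to an open subset $U'$ on which all functions $h_i$
occurring in $\omega$ are units.
The class of $\dlog h_1 \wedge \dots \wedge \dlog h_n$
lies in $F^n H^n(U')$ and is a multiple of a rational class,
so that it also lies in the conjugate $\overline{F^n}$.
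Therefore
$$
 [\omega|_{U'}] \in F^n \cap \overline{F^n} \cap W_{2n-1},
$$
and this intersection is zero in any mixed Hodge structure.
Since logarithmic forms inject into cohomology \cite{Del},
we get $\omega = 0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weinstein}]
By Theorem \ref{th:motivic}, every quotient of $\cW(M)$
has a motivic Calabi--Yau class of degree $n$.
Bimodules over $D^b \coh U$ are complexes on $U \times U$ \cite{Toe},
and $\Delta^!$ is $\omega_U^{-1}[-\dim U]$ placed on the diagonal.
The existence of a Calabi--Yau class of degree $n$ forces $\dim U = n$.
On an affine open subset, $\HH_n = \Omega^n$ is an invertible module
over the ring of functions, and the Calabi--Yau classes are its generators.
Hence the associated $n$-form vanishes nowhere.
Proposition \ref{pr:dlog} and Lemma \ref{lm:maximal} give the rest.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weinstein}]
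For an open subset $U \subset X$,
the category $D^b \coh U$ is a quotient of $D^b \coh X$.
For the first part, let $U$ be the complement, in one component,
of all the others.
That component is a compactification of $U$
with simple normal crossing boundary.

For the second part, take $U = \bA^1 \times Z$ after shrinking $Z$
so that it is smooth and has a nowhere-vanishing top form $\eta$.
A non-zero top form on $U$ is $h \, dt \wedge \eta$,
where $h$ is a polynomial in the coordinate $t$ of $\bA^1$.
It has a pole of order at least two along $t = \infty$,
so that it is not a dlog form.

The third part follows from the second.
Indeed, $\bC \Gamma$ is derived equivalent to a smooth toric
Calabi--Yau 3-fold with at least one toric divisor \cite{IU},
and such a 3-fold contains $\bA^1 \times (\bC^\times)^2$.
\end{proof}

\section{An anticanonical divisor from an exact Lefschetz fibration}
\label{sc:divisor}

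This section is devoted to Theorem \ref{th:lefschetz}.
Let $F$ be the fiber of $p$, and put
$$
 m = n - 1 \ge 1, \qquad d = \dim Y, \qquad
 \cC = \cW(F), \qquad \cA = D^b \Fuk p .
$$
Let $V_1, \dots, V_r$ be the vanishing cycles
and $T_1, \dots, T_r$ be the corresponding exceptional collection in $\cA$.
The inclusion of the directed subcategory defines a functor
$g : \cA \to \cC$ with $gT_i = V_i$.
As $V_i$ is compact, $\hom(c, V_i)$ and $\hom(V_i, c)$ have
finite-dimensional cohomology for every $c \in \cC$.
Hence $g$ has a left adjoint $f : \cC \to \cA$.
It is a Lefschetz functor of degree $m$,
by \eqref{eq:triangle} and because $V_i$ is an $m$-sphere.

Theorem \ref{th:motivic} provides a motivic Calabi--Yau class $\sigma$
on $\cC$.
Choose $\tau$ as in Lemma \ref{lm:lift}.
Under the equivalence $\cA \cong D^b \coh Y$,
the triangle \eqref{eq:s} reads
\begin{equation} \label{eq:sY}
 fg \to \id \xrightarrow{\ s\ } (-) \otimes \omega_Y^{-1}[n-d].
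\end{equation}
Here $s$ is a morphism between shifted line bundles on the diagonal
of $Y \times Y$.
It vanishes if $n < d$, and it is a section of $\omega_Y^{-1}$ if $n = d$.
This is Seidel's noncommutative anticanonical divisor \cite{Sei2}.
The main point is that it cannot vanish:

\begin{lemma} \label{lm:nonzero}
If $n \le d$, then $s \ne 0$.
\end{lemma}

\begin{proof}
Assume that $s = 0$.
Let $\cB \subset \cC$ be the full subcategory on the objects $V_i$.
The restriction functor
$$
 \rho : \Mod \cB \to \Mod \cA = D_{\mathrm{qc}}(Y)
$$
is conservative and preserves colimits,
and its left adjoint $\lambda$ extends $g$.
For $T, G \in \cA$ one has
$\hom(T, \rho \lambda G) = \hom(gT, gG) = \hom(fgT, G)$.
By \eqref{eq:sY}, we get
\begin{equation} \label{eq:monad}
 \rho \lambda G \cong G \oplus (G \otimes \omega_Y)[d - n + 1],
\end{equation}
where the unit of the adjunction is the inclusion of the first summand.
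Note that $d - n + 1 \ge 1$.

Equip $\Mod \cB$ with the $t$-structure whose non-positive part is
generated, under colimits and extensions, by the objects $\lambda G$
for coherent sheaves $G$.
The functor $\rho$ is left $t$-exact by adjunction,
and right $t$-exact by \eqref{eq:monad}.
On the hearts, $\rho$ has the left adjoint $H^0 \lambda$,
and \eqref{eq:monad} shows that the unit is an isomorphism.
Since $\rho$ is conservative, it is an equivalence on the hearts.

Let $\cC' = \rho^{-1}(D^b \coh Y)$.
This is the category of $\cB$-modules with finite-dimensional cohomology.
It inherits a bounded $t$-structure,
and $\rho$ identifies its heart with $\coh Y$.
The theorem of the heart \cite{Bar} says that the connective $K$-theory
of a stable category with a bounded $t$-structure is that of its heart.
Thus $\rho$ induces an equivalence $K(\cC') \cong K(\cA)$,
and \eqref{eq:vanishing} gives $\pi_m E(\cC') = 0$.
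As $\sigma$ is motivic, it goes to zero in $\HH_m(\cC')$ under the functor
$$
 \cC \to \cC', \qquad c \mapsto \hom(-, c)|_\cB .
$$

On the other hand, the functor $\hom$ from $\cB^{\mathrm{op}} \otimes \cC$
to perfect complexes induces a pairing on Hochschild homology.
Pairing with a Calabi--Yau class gives a trace on $\cB$
which is non-degenerate, in the sense that it induces isomorphisms
$\hom(V_i, V_j) \cong \hom(V_j, V_i)^\vee[-m]$ \cite[Theorem 3.1]{BD}.
This functor factors through $\cB^{\mathrm{op}} \otimes \cC'$,
so that the trace associated with $\sigma$ is zero.
Hence all $V_i$ are zero objects, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lefschetz}]
Lemma \ref{lm:nonzero} rules out $n < d$.
If $n = d$, then it shows that the zero locus $D$ of $s$
is an anticanonical divisor.
Put $U = Y \setminus D$.

For a closed point $x \in U$, the triangle \eqref{eq:sY}
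gives $fg\,\cO_x = 0$.
Then $\hom(g\cO_x, g\cO_x) = 0$, so that $g\cO_x = 0$
and $\hom(fc, \cO_x) = 0$ for all $c \in \cC$.
In other words, the restriction $q : D^b \coh Y \to D^b \coh U$
satisfies $qf = 0$.
By Proposition \ref{pr:relative} and Lemma \ref{lm:lift},
the inverse of $s|_U$ is a motivic class in $\HH_n(U)$.

We have two identifications of the sheaf of top Hochschild homology on $Y$
with $\omega_Y$, one through $\Delta^!$
and one through the Hochschild--Kostant--Rosenberg map.
They differ by a unit on $Y$, which is a constant.
Proposition \ref{pr:dlog} now shows that $\omega = s^{-1}$,
which is the form with divisor $-D$, is a dlog form.

Consequently $\omega$ has at most simple poles on every smooth birational
model of $Y$.
This says that $D$ is reduced and that $(Y, D)$ is log canonical.
By Lemma \ref{lm:maximal}, on a log resolution there is a point
where $n$ components of the polar divisor meet.
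Its image is a zero-dimensional log canonical center.
\end{proof}

\section{Arithmetic of the volume form}
\label{sc:arithmetic}

The passage from $K$ to $E$ served only to obtain \eqref{eq:vanishing}.
In two situations $K$-theory itself can be used,
and this gives finer information.

\begin{proposition} \label{pr:arithmetic}
\leavevmode
\begin{enumerate}
\item
Let $n \le 5$.
In Theorem \ref{th:weinstein}, the form can be chosen so that its class
lies in $H^n(U, \bQ)$.
The same holds for $U = Y \setminus D$ in Theorem \ref{th:lefschetz}
if the local systems are trivial.
\item
Let $M$ be a Weinstein manifold of any dimension
and $U$ be a smooth connected variety over $\bF_p$.
If $D^b \coh U$ is a quotient of $\cW(M; \bF_p)$,
then $U$ is Frobenius split.
\end{enumerate}
\end{proposition}

\begin{proof}
For the first part, note that all categories and functors in the induction
are defined over $\bZ$.
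Replace $E$ by the rational $K$-theory of these integral forms,
with the trace followed by complexification.
The groups $K_m(\bZ)$ are finite for $1 \le m \le 4$ \cite{Bor},
so that \eqref{eq:vanishing} holds in all degrees where
Lemma \ref{lm:lift} uses it.
Hence the form can be chosen as the trace of an element of
$K_n(U) \otimes \bQ$.
Its de Rham class is then a component of the Chern character
of that element.
This is rational up to a power of $2 \pi \sqrt{-1}$,
since the Chern character factors through topological $K$-theory
\cite{Bla}.

For the second part, replace $E$ by $K \otimes \bZ_{(p)}$.
The groups $K_m(\bF_p)$ for $m > 0$ are finite of order prime to $p$
\cite{Qui}, so that \eqref{eq:vanishing} holds again.
As in the proof of Theorem \ref{th:weinstein}, we obtain a
nowhere-vanishing top form $\omega$ which is the trace
of an element of $K_n(U)$.
For the function field $L$ of $U$, the group $K_n(L)/p$ is generated
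by symbols \cite{GL}.
Thus $\omega$ is a sum of forms $\dlog h_1 \wedge \dots \wedge \dlog h_n$,
and it is fixed by the Cartier operator $C$.
The map $h \mapsto C(h \omega)/\omega$ is a Frobenius splitting.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surface}]
Let $D$ be the divisor given by Theorem \ref{th:lefschetz}.
Since $(Y, D)$ is log canonical with a zero-dimensional center,
$D$ is a nodal curve with at least one node.
The existence of a full exceptional collection implies
$H^1(\cO_Y) = 0$.
Hence $Y$ is rational by Castelnuovo's criterion, and $D$ is connected.
As $\omega_D$ is trivial, $D$ is a cycle of rational curves.

Normalize $\omega$ so that its residues at the nodes are $\pm 1$.
The values of the period point of $(Y, D)$ are, up to inversion, the numbers
$$
 \exp \left( \frac{1}{2 \pi \sqrt{-1}} \int_\gamma \omega \right),
 \qquad \gamma \in H_2(Y \setminus D, \bZ),
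$$
see \cite{Fri}.
If the local systems are trivial, then by Proposition \ref{pr:arithmetic}
every period of $\omega$ is a rational multiple of its period
$(2\pi\sqrt{-1})^2$ on a small torus around a node.
So these numbers are roots of unity.

Finally, an anticanonical curve on the surface $w^2 = z^3 + x^6 + y^6$
is cut out by a linear form in $x$ and $y$.
It is a curve $w^2 = z^3 + c\,t^6$,
which is smooth if $c \ne 0$ and cuspidal if $c = 0$.
None of them is a cycle of rational curves.
\end{proof}

\end{document}
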